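\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{result}[theorem]{Result}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\FF}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\Ent}{\mathrm H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\eps}{\varepsilon}
\title{The non-existence of ovoids in polar spaces of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

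\begin{abstract}
An ovoid of a polar space is a set of points meeting every generator exactly once. No ovoid is known in a finite classical polar space of rank greater than four. Using the code of points and hyperplanes, Blokhuis and Moorhouse excluded ovoids of hyperbolic quadrics, and Moorhouse those of Hermitian varieties, when the rank is large in terms of the characteristic. We prove that there is an absolute constant $n_0$ such that no finite classical polar space of rank at least $n_0$ has an ovoid, whatever the field. We also obtain a bound on partial ovoids which is uniform in the field.
\end{abstract}
{\bf Keywords}: ovoid; polar space; hyperbolic quadric; Hermitian variety; stability; sum-product.

{\bf MSC: 51E20, 51A50, 11B30}

\section{Introduction}
Consider a finite classical polar space of rank $n\geq 2$ over a field of characteristic $p$. A \emph{partial ovoid} is a set of pairwise non-collinear points, and it is an \emph{ovoid} if it meets every generator. An ovoid has $q^{n-1}+1$ points in $\cQ^+(2n-1,q)$, $q^n+1$ points in $\cQ(2n,q)$ and $\mathcal W(2n-1,q)$, $q^{n+1}+1$ points in $\cQ^-(2n+1,q)$, $q^{2n-1}+1$ points in $\cH(2n-1,q^2)$, and $q^{2n+1}+1$ points in $\cH(2n,q^2)$; see \cite{DKM}.

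The largest rank in which ovoids are known is four. For instance, $\cQ^+(7,p)$ has an ovoid for every prime $p$ \cite{CKW}. In rank at least four there are no ovoids in symplectic spaces, in elliptic or parabolic quadrics, or in $\cH(2n,q^2)$, by results of Thas \cite{Th} and of Gunawardena and Moorhouse \cite{GM}.

For the two remaining families, $\cQ^+(2n-1,q)$ and $\cH(2n-1,q^2)$, it is a long-standing problem whether ovoids exist in arbitrarily large rank. Some small fields are treated in \cite{DM,Ka,Sh}, and ranks which are large in terms of $q$ in \cite{BDI,Kl}. Blokhuis and Moorhouse \cite{BM} and Moorhouse \cite{Mo} proved that an ovoid forces, respectively,
\[
p^{n-1}\leq \tbinom{p+2n-2}{2n-1}-\tbinom{p+2n-4}{2n-1}\quad\text{and}\quad
p^{2n-1}\leq \tbinom{p+2n-2}{2n-1}^2-\tbinom{p+2n-3}{2n-1}^2 .
\]
These inequalities bound $n$ by a quantity of order $\sqrt p$. To our knowledge, no rank had been excluded for all $q$ in either family.

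Aguglia, Bartoli, Storme and Weiner \cite{ABSW} recognize Hermitian varieties from the fact that their characteristic vector is a linear combination of hyperplanes. They feed this relation into a stability theorem \cite{SzW}, which forces linear structure, and then test the resulting sections against the given parameters. Our argument has a loosely similar outline, with a different stability theorem, and gives the following.

\begin{theorem}\label{mainth}
There is an absolute constant $n_0$ such that no finite classical polar space of rank $n\geq n_0$ has an ovoid. In particular, $\cQ^+(2n-1,q)$ and $\cH(2n-1,q^2)$ have no ovoid for any $n\geq n_0$ and any prime power $q$.
\end{theorem}

The relation we use is this. If $\mathcal Y$ is a subset of a partial ovoid $\cO$, and $v^S$ is the characteristic vector of $S$, then
\begin{equation}\label{code}
v^{\mathcal Y}=\sum_{P\in\mathcal Y}v^{P^\perp}\quad\text{on the points of }\cO .
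\end{equation}
Read modulo $p$, this is the argument of \cite{BM}, and it disposes of small characteristics. Read over $\mathbb C$, it produces a set of vectors which is nearly closed under addition. Our stability theorem, Theorem \ref{stab}, shows that this set is close to a subspace over a subfield, and a suitable section of $\cO$ then contains two collinear points.

Furthermore, the proof applies to large partial ovoids; see Section \ref{partial}. The constant $n_0$ that it gives is very large, and we do not compute it. In particular, the cases $\cQ^+(9,q)$ and $\cH(5,q^2)$ remain open for general $q$.

\section{Preliminaries}
In this section $V$ is a finite abelian group, and all subsets are non-empty. Logarithms are natural. Throughout the paper, $C_1,C_2,\ldots$ and the constants implied by $O(\cdot)$ are absolute.

\begin{result}[Pl\"unnecke, Ruzsa; see \cite{Ru}]\label{PR}
Let $S,T,Z\subseteq V$. Then $|S+T|\,|Z|\leq |S+Z|\,|T+Z|$. If $|S+S|\leq L|S|$ or $|S-S|\leq L|S|$, then every sumset $\pm S\pm\cdots\pm S$ with $j$ terms has at most $L^j|S|$ elements.
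\end{result}

We also note that if a coset of a subgroup $W$ contains $z\geq1$ elements of $S$, then
\begin{equation}\label{cosets}
S\text{ meets at most }|S+S|/z\text{ cosets of }W .
\end{equation}

\begin{result}[Balog, Szemer\'edi, Gowers; see \cite{TV}]\label{BSG}
Let $L\geq2$. If $x_1+x_2=x_3+x_4$ has at least $|S|^3/L$ solutions in $S$, then some $S'\subseteq S$ satisfies $|S'|\geq L^{-O(1)}|S|$ and $|S'+S'|\leq L^{O(1)}|S|$.
\end{result}

We write $\Ent$ for Shannon entropy and $\mathsf U_S$ for a uniform random element of $S$. The \emph{Ruzsa distance} of two $V$-valued random variables is
\[\dist[X;Y]=\Ent(X-Y)-\tfrac12\Ent(X)-\tfrac12\Ent(Y),\]
where $X$ and $Y$ are taken to be independent.

\begin{result}[see \cite{GMT}]\label{ent}
The Ruzsa distance is symmetric and satisfies the triangle inequality. For every homomorphism $\pi$,
\[|\Ent(\pi X)-\Ent(\pi Y)|\leq 2\dist[\pi X;\pi Y]\leq 2\dist[X;Y].\]
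\end{result}

\begin{result}[{\cite[Proposition 1.2]{GMT}}]\label{entset}
If $\dist[X;X]\leq k$, then there is a set $S$ with $\dist[\mathsf U_S;X]=O(k+1)$ and $|S-S|\leq e^{O(k+1)}|S|$.
\end{result}

\begin{result}[\cite{Sm}]\label{prank}
The $\FF_p$-code spanned by the hyperplanes of $\PG(d-1,p^f)$ has dimension $\binom{p+d-2}{d-1}^f+1$.
\end{result}

For a probability distribution $\mu$ on $V$ and a character $\xi$, put $\hat\mu(\xi)=\sum_x\mu(x)\xi(x)$ and $\|\mu\|^2=\sum_x\mu(x)^2$. Then $\sum_\xi|\hat\mu(\xi)|^2=|V|\,\|\mu\|^2$. We write the character group additively and set
\[\Spec_\alpha(\mu)=\{\xi:|\hat\mu(\xi)|\geq\alpha\}.\]
For a set $S$, the symbols $\hat S$ and $\Spec_\alpha(S)$ refer to the uniform distribution on $S$. In a vector space, $tS$ always denotes the \emph{dilate} $\{tx:x\in S\}$.

\section{Proof of Theorem \ref{mainth}}\label{proof}
Let $r$ be an integer larger than a suitable absolute constant, and put $\Phi=r^{3/2}$. Implied constants do not depend on $r$. The statements up to the end of the proof of Theorem \ref{stab} hold over every finite field and do not involve polar spaces.

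\begin{lemma}\label{spec}
Let $\mu,\mu'$ be probability distributions supported in $S,S'\subseteq V$, and let $0<\alpha\leq1$.
\begin{itemize}
\item[\rm(i)] $|\Spec_\alpha(\mu)|\leq\alpha^{-2}|V|\,\|\mu\|^2$. If $2\alpha^2|S+S|\,\|\mu\|^2\leq1$, then also $|\Spec_\alpha(\mu)|\geq|V|/(2|S+S|)$.
\item[\rm(ii)] $|\Spec_\alpha(\mu)+\Spec_\alpha(\mu')|\leq\alpha^{-4}|V|\,|S+S'|\,\|\mu\|^2\|\mu'\|^2$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The upper bound follows from Parseval's identity. Next, we have $\sum|\hat\mu|^4=|V|\,\|\mu*\mu\|^2\geq|V|/|S+S|$, and the characters outside $\Spec_\alpha(\mu)$ contribute at most $\alpha^2|V|\,\|\mu\|^2$.

(ii) For $v\in S+S'$ put $f_v(x)=\mu(x)\mu'(v-x)$. Then
\[\sum_v\overline{\xi'(v)}\,\hat f_v(\xi+\xi')=\hat\mu(\xi)\,\overline{\hat\mu'(\xi')}.\]
By Cauchy--Schwarz, every $\zeta$ in the sumset satisfies $\sum_v|\hat f_v(\zeta)|^2\geq\alpha^4/|S+S'|$. On the other hand, $\sum_\zeta\sum_v|\hat f_v(\zeta)|^2=|V|\,\|\mu\|^2\|\mu'\|^2$.
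\end{proof}

The next proof uses the polynomial argument for the joints problem \cite{KSS,Qu}.

\begin{lemma}\label{joints}
Let $V$ be a finite vector space over a field $E$, let $K\geq r^{10}$ and $s=\log K$. Let $R'\subseteq E$ with $K/4\leq|R'|\leq K$. Suppose that $S\subseteq V$ satisfies $|S+tS|\leq L|S|$ for all $t\in R'$, and that $\log(L|S|)\leq2r^2s$. Then at least $|S|/(2L)$ elements of $S$ lie in one coset of a subspace $W$ with $s\dim W\leq4\log(L|S|)$.
\end{lemma}
\begin{proof}
In the affine space $E\oplus V$, take the $|S|^2$ lines $\{(t,x+ty):t\in E\}$ with $x,y\in S$, and the points $(t,z)$ with $t\in R'$ and $z\in S+tS$. There are at most $|R'|L|S|$ points and exactly $|R'||S|^2$ incidences. Repeatedly delete a line with fewer than $|R'|/2$ remaining points, or a point on fewer than $|S|/(2L)$ remaining lines. Fewer than $|R'||S|^2$ incidences are lost, so a non-empty set $\Pi$ of points remains.

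Let $w_1$ be the least dimension spanned by the directions $(1,y)$ of the remaining lines through a point of $\Pi$. Distinct lines through a point have distinct $y$. Hence at least $|S|/(2L)$ elements of $S$ lie in an affine subspace of dimension $w_1-1$, and we may assume $w_1\geq2$. Put $w=\min(w_1,\lfloor K^{1/4}/8\rfloor)$ and $m=\lceil K/8\rceil$.

Over the algebraic closure of $E$, project generically onto a space of dimension $w$. The points of $\Pi$ stay distinct, and the directions at each of them span the image. Let $f$ be a non-zero polynomial of least degree vanishing on the projected points. If $\deg f<m$, then $f$ vanishes on all remaining lines, so its partial derivatives vanish on the points. By minimality they are zero, so $f$ is a $p$-th power, which contradicts minimality. Thus $\deg f\geq m$, and
\[KL|S|\geq|\Pi|\geq\binom{m-1+w}{w}\geq(m/w)^w\geq K^{3w/4}.\]
As $w\geq2$, this gives $sw\leq4\log(L|S|)\leq8r^2s$. Therefore $w<\lfloor K^{1/4}/8\rfloor$, so $w=w_1$.
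\end{proof}

We can now state the stability theorem. It is a sum-product theorem in the spirit of \cite{BKT}, but it is uniform in the dimension, and $K$ may be arbitrarily small compared with $|F|$.

\begin{theorem}\label{stab}
Let $V$ be a finite vector space over a field $F$, and let $\emptyset\ne G\subseteq V$. Let $R\subseteq F^*$ contain $1$ and have $K\geq r^{10}$ elements. Suppose that $|G+tG|\leq K^r|G|$ for all $t\in R$. Then there are a subfield $E$ with $|E|\geq K/2$ and an $E$-subspace $W$ of $V$ such that
\begin{equation}\label{near}
|G+W|\leq|E|^{\Phi}\min(|G|,|W|).
\end{equation}
\end{theorem}

We first set up the proof. Put $s=\log K$, $k=r^{5/4}s$ and $\lambda=s/24$. Call a subfield $E$ \emph{heavy} if
\[|R\setminus E|/K\leq\min(1/4,\,4k/\log|E|).\]
The field $F$ is heavy. Fix a minimal heavy subfield $E$ and put $R_0=R\cap E$ and $\ell=\log|E|$. Then $|E|\geq|R_0|\geq3K/4$, so $\ell\geq s/2$. By minimality, $R_0$ generates $E$.

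At most $2p^j$ elements have degree at most $j$ over $\FF_p$. So some element of $R_0$ generates a field of order at least $K/4$. A proper extension at least squares the order. Hence we can fix $A\subseteq R_0$, with $1\in A$ and $|A|=O(\log r)$, such that $\FF_p(A)=E$ or $\log|\FF_p(A)|\geq16k$.

Until the end of the proof of Theorem \ref{stab}, all spaces and dimensions are over $E$. An \emph{ensemble} $\cX$ on a finite space $V$ is a Borel probability measure on the simplex of distributions on $V$. We view it as a random variable $X$ whose distribution is given as side information, and all entropies are conditional on the side information. An independent copy $X'$ carries independent side information. Distances between ensembles are defined by averaging, so Result \ref{ent} remains valid. For $t\in E^*$ put
\[\delta_t(\cX)=\Ent(X+tX')-\Ent(X)=\dist[\cX;-t\cX],\qquad
\delta(\cX)=\frac1{|R_0|}\sum_{t\in R_0}\delta_t(\cX)+\sum_{a\in A}\delta_a(\cX).\]
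The hypothesis of the theorem gives $\delta(\mathsf U_G)\leq(1+|A|)rs\leq k$.

For subspaces $U\leq W$, the \emph{section} of $\cX$ on $W/U$ is obtained by adding the coset $X+W$ to the side information, translating into $W$, and reducing modulo $U$. We write $\delta_t(U,W)$ and $\delta(U,W)$ for its values of $\delta_t$ and $\delta$. Its entropy and co-entropy are
\[h(U,W)=\Ent(X\bmod U\mid X\bmod W),\qquad h^*(U,W)=\ell\dim(W/U)-h(U,W).\]
Both are non-negative and additive along chains of subspaces. If $\pi$ is a linear map and $Z=X+tX'$, then $\Ent(Z)\geq\Ent(\pi Z)+\Ent(Z\mid\pi X,\pi X')$. This gives the fibring inequality of \cite{GMT,GGMT}:
\begin{equation}\label{fib}
\delta_t(U,W')+\delta_t(W',W)\leq\delta_t(U,W)\qquad\text{for }U\leq W'\leq W.
\end{equation}
In particular, passing to a section increases no $\delta_t$.

\begin{lemma}\label{zero}
If $\delta(\cX)\leq k$ and $\delta_a(\cX)=0$ for all $a\in A$, then there is an $E$-subspace $\Gamma$ such that every distribution in the support of $\cX$ is uniform on a coset of $\Gamma$.
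\end{lemma}
\begin{proof}
Since $\delta_1=0$, any two distributions $Y,Y'$ in the support satisfy $\Ent(Y+Y')=\Ent(Y)=\Ent(Y')$. So each is invariant under the differences of the values of the other. Hence they are all uniform on cosets of one additive subgroup $\Gamma$, and $\delta_t=\log(|\Gamma+t\Gamma|/|\Gamma|)$.

The subfield $E'=\{t\in E:t\Gamma\subseteq\Gamma\}$ contains $A$. Suppose $E'\neq E$, and put $\ell'=\log|E'|$. Then $16k\leq\ell'\leq\ell/2$. For $t\in R_0\setminus E'$ we have $\delta_t\geq\ell'$, because $\Gamma+t\Gamma$ is an $E'$-subspace larger than $\Gamma$. Thus
\[|R\setminus E'|/K\leq4k/\ell+k/\ell'\leq4k/\ell'\leq1/4.\]
So $E'$ is heavy, a contradiction.
\end{proof}

\begin{lemma}\label{cover}
There is a constant $C_1\geq1$ with the following property. Let $\cX$ be an ensemble on a space $V$ with $\delta(\cX)\leq k$, and put $\eta=C_1(\delta(\cX)+1)$.
\begin{itemize}
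\item[\rm(i)] If $h(0,V)\leq r^2s$, then some subspace $W$ satisfies $s\dim W\leq4h(0,V)+\eta$ and $h(W,V)\leq\eta$.
\item[\rm(ii)] If $h^*(0,V)\leq r^2s$, then some subspace $U$ satisfies $s\codim U\leq4h^*(0,V)+\eta$ and $h^*(0,U)\leq\eta$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $\delta=\delta(\cX)$. As $1\in A$, some distribution $Y$ has $\dist[Y;-\cX]\leq\delta$. Then $\dist[Y;Y]$ and $\dist[Y;\cX]$ are at most $2\delta$. Result \ref{entset} gives a set $S$ with $\dist[\mathsf U_S;\cX]=O(\delta+1)$ and $|S\pm S|\leq e^{O(\delta+1)}|S|$. By Result \ref{ent}, replacing $\cX$ by $\mathsf U_S$ changes every value of $h$ and $h^*$ by $O(\delta+1)$.

The set $R'=\{t\in R_0:\delta_t(\cX)\leq2\delta\}$ contains $1$ and has at least $K/4$ elements. For $t\in R'$ we have $\dist[\mathsf U_S;-t\mathsf U_S]=O(\delta+1)$. So some set $Z=S\cap(x-tS)$ has at least $e^{-O(\delta+1)}|S|$ elements. Result \ref{PR} gives $|S+tS||Z|\leq|S+S||S-S|$. Hence $|S+tS|\leq L|S|$ for all $t\in R'$, where $L=e^{O(\delta+1)}$.

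(i) Apply Lemma \ref{joints} to $S$. By \eqref{cosets}, $S$ meets at most $2L^2$ cosets of the resulting subspace $W$. Both claims follow.

(ii) Identify the characters with the dual space $V^*$, by means of a non-trivial additive character of $E$. Put $\alpha=(2L)^{-1/2}$ and $\Sigma=\Spec_\alpha(S)$. Since $t\Sigma=\Spec_\alpha(t^{-1}S)$, Lemma \ref{spec} gives
\[\frac{|V|}{2L|S|}\leq|\Sigma|\leq\frac{2L|V|}{|S|},\qquad|\Sigma+t\Sigma|\leq8L^4|\Sigma|\quad(t\in R').\]
By Lemma \ref{joints}, at least $|\Sigma|/(16L^4)$ elements of $\Sigma$ lie in a coset $\xi_0+\Xi$ of a subspace with $s\dim\Xi\leq4h^*(0,V)+O(\delta+1)$. Let $U$ be the annihilator of $\Xi$, and let $z$ be the largest number of elements of $S$ in a coset of $U$. Then
\[\frac{|V|}{64L^6|S|}\leq\sum_{\xi\in\xi_0+\Xi}|\hat S(\xi)|^2\leq\frac{|\Xi|\,z}{|S|},\]
so $z\geq|U|/(64L^6)$. By \eqref{cosets}, $S$ meets at most $64L^7|S|/|U|$ cosets of $U$. Therefore $h^*(0,U)=O(\delta+1)$.
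\end{proof}

Call an ensemble on $V$ \emph{$m$-balanced} if $\dim V\geq m$ and
\begin{itemize}
\item[(a)] $h(W,V)\geq\lambda\codim W$ whenever $\codim W\leq m$;
\item[(b)] $h^*(0,U)\geq\lambda\dim U$ whenever $\dim U\leq m$.
\end{itemize}
In the next proof an extremal variable is compared with its sums and its fibres. This device is due to Gowers, Green, Manners and Tao \cite{GGMT}.

\begin{proposition}\label{balanced}
Put $c=1/(8C_1)$, and let $m$ be an integer with $0\leq m\leq r^2$. If $\cX$ is $m$-balanced and $\delta(\cX)\leq k$, then $\delta(\cX)\geq c\lambda m$.
\end{proposition}
\begin{proof}
We use induction on $\dim V$, and may assume $m\geq1$. The $m$-balanced ensembles on $V$ form a weakly compact set on which $\delta$ and $h$ are continuous. So we may assume that $\cX$ minimizes $\delta$ on this set and, subject to this, maximizes $h(0,V)$. An ensemble of cosets of one $E$-subspace is not $1$-balanced. Hence Lemma \ref{zero} gives $a\in A$ with $\delta_a(\cX)>0$.

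Let $\cX^+$ be the ensemble $X+aX'$, and let $\cX^-$ be $X$ with $X+aX'$ added to the side information. Applying \eqref{fib} to $(X,X')$ and the kernel of $(x,x')\mapsto x+ax'$, we get
\[\delta(\cX^+)+\delta(\cX^-)\leq2\delta(\cX).\]
The entropies $h^\pm$ of $\cX^\pm$ satisfy, for every subspace $W$,
\begin{equation}\label{pm}
h^+(W,V)=h(W,V)+\delta_a(W,V),\qquad h^-(0,W)=h(0,W)-\delta_a(0,W).
\end{equation}
The first identity is the definition of $\delta_a$. For the second, let $\pi$ be reduction modulo $W$. Then $h^-(0,W)=\Ent(X,X'\mid\pi X,\pi X')-\Ent(X+aX'\mid\pi X,\pi X')$.

If both $\cX^+$ and $\cX^-$ were $m$-balanced, then $\cX^+$ would be a minimizer of larger entropy. So one of them is not. By \eqref{pm}, $\cX^+$ satisfies (a) and $\cX^-$ satisfies (b).

Suppose that $\cX^-$ violates (a) at $W_0$. Put $g(W)=h(W,V)-\lambda\codim W$. By \eqref{pm} and \eqref{fib},
\[g(W_0)<\delta_a(0,V)-\delta_a(0,W_0)\leq\delta(0,V)-\delta(0,W_0).\]
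Among the subspaces of $W_0$ of codimension at most $m$ in $V$, let $W$ minimize $g$, and put $j=\codim W\geq1$. The section on $W$ is $(m-j)$-balanced: (a) holds by minimality and (b) is inherited. By induction, $\delta(0,W)\geq c\lambda(m-j)$. It remains to prove that
\begin{equation}\label{drop}
\delta(0,V)-\delta(0,W)\geq c\lambda j.
\end{equation}
The left side is at least $\delta(0,V)-\delta(0,W_0)>g(W_0)\geq g(W)$. So we may assume $g(W)\leq2\lambda j$, that is, $h(W,V)\leq3\lambda j$. Apply Lemma \ref{cover}(i) to the section on $V/W$, with $\eta=C_1(\delta(W,V)+1)$. We get $W_1\geq W$ with $\dim(W_1/W)\leq j/2+\eta/s$ and $h(W_1,V)\leq\eta$. By (a), $\lambda(j/2-\eta/s)\leq\eta$, so $\eta\geq\lambda j/4$. As $r$ is large, $\lambda\geq8C_1$, and therefore $\delta(W,V)\geq c\lambda j$. Now \eqref{fib} gives \eqref{drop}.

Suppose instead that $\cX^+$ violates (b) at $U_0$. Put $g^*(U)=h^*(0,U)-\lambda\dim U$. Now \eqref{pm} and \eqref{fib} give $g^*(U_0)<\delta(0,V)-\delta(U_0,V)$. Let $U$ minimize $g^*$ among the subspaces containing $U_0$ of dimension at most $m$, and put $j=\dim U$. The section on $V/U$ is $(m-j)$-balanced, so it suffices to prove $\delta(0,V)-\delta(U,V)\geq c\lambda j$. As before, we may assume $h^*(0,U)\leq3\lambda j$. Lemma \ref{cover}(ii), with $\eta=C_1(\delta(0,U)+1)$, gives $U_1\leq U$ with $\dim U_1\geq j/2-\eta/s$ and $h^*(0,U_1)\leq\eta$. Then (b) yields $\delta(0,U)\geq c\lambda j$, and \eqref{fib} finishes the proof.
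\end{proof}

\noindent{\bf Proof of Theorem \ref{stab}: }
Take $\cX=\mathsf U_G$, $m=\lfloor k/(c\lambda)\rfloor+1=O(r^{5/4})$ and $b=3C_1(k+1)$. By Proposition \ref{balanced}, no section of $\cX$ is $m$-balanced. Choose $U\leq W$ minimizing
\[h(W,V)+h^*(0,U)+\lambda\dim(W/U).\]
Comparing with smaller $W$ and larger $U$, we see that the section on $W/U$ satisfies (a) and (b). Hence $\dim(W/U)<m$. Comparing with $W'\geq W$ and $U'\leq U$, we get
\begin{equation}\label{thin}
h(W,W')\leq\lambda\dim(W'/W),\qquad h^*(U',U)\leq\lambda\dim(U/U').
\end{equation}

We claim that $h(W,V)<b$. Otherwise let $V_1\geq W$ be minimal with $h_1=h(W,V_1)\geq b$. If $h_1\geq b+\lambda m$, then the section on $V_1/W$ is $m$-balanced. Indeed, (a) follows from the minimality of $V_1$, while (b) and the bound on the dimension follow from \eqref{thin} and $\ell\geq2\lambda$. So $h_1<b+\lambda m\leq r^2s$. Lemma \ref{cover}(i) and \eqref{thin} now give
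\[h_1\leq\frac{\lambda}{s}\Big(4h_1+\frac b3\Big)+\frac b3 .\]
Thus $h_1<b$, a contradiction.

In the same way $h^*(0,U)<b$. Otherwise take $U_1\leq U$ maximal with $h_1=h^*(U_1,U)\geq b$. The section on $U/U_1$ is $m$-balanced if $h_1\geq b+\lambda m$. If $h_1<b+\lambda m$, then Lemma \ref{cover}(ii) and \eqref{thin} give the inequality above.

Since $h(W,V)<b$, some coset of $W$ contains at least $e^{-b}|G|$ elements of $G$. By \eqref{cosets}, $|G+W|\leq K^re^b|W|$. Also $\log|G|\geq h(0,U)\geq\log|W|-m\ell-b$. As $rs+2b+m\ell=O(r^{5/4})\ell\leq\Phi\ell$, we obtain \eqref{near}. \qed

\bigskip
We now turn to polar spaces. Let $\cO$ be a partial ovoid of a non-singular quadric over $F=\FF_q$, or of a non-singular Hermitian variety over $F=\FF_{q^2}$. Let $V$ be the underlying vector space and $d=\dim_FV$. Put $N=|V|^{1/2}$ and $D=\exp(r^{1/3})$. We assume that
\begin{equation}\label{assume}
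d\geq r^{11}\qquad\text{and}\qquad|\cO|\geq\frac N{Dq},
\end{equation}
and derive a contradiction. This proves Theorem \ref{mainth}, because an ovoid has more than $N/q$ points, and the symplectic spaces are covered by \cite{Th}.

\subsection{Case $p\leq r^{10}$}
\noindent{\bf Proof of Theorem \ref{mainth} (case $p\leq r^{10}$): }
We argue as in \cite{BM}. By \eqref{code}, the tangent hyperplanes at the points of $\cO$ are linearly independent codewords. Write $|F|=p^f$. Since $p\leq d^{10/11}$ and $d$ is large, Result \ref{prank} gives
\[|\cO|\leq d^{(p-1)f}+1\leq2^{df/4}\leq N^{1/2}<N/(Dq).\]
This contradicts \eqref{assume}. \qed

\subsection{Case $p>r^{10}$}
Now $p$ is odd. So the polar space is defined by a non-degenerate symmetric or Hermitian form $B$, linear in the first argument. Let $\psi$ be the canonical additive character of $F$. We identify $\xi\in V$ with the character $x\mapsto\psi(B(\xi,x))$, and note that $\psi(B(\xi,x))=\psi(B(x,\xi))$.

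A \emph{lift} is a non-empty set $Y$ of vectors representing distinct points of $\cO$. Let $\nu_Y$ be the distribution of $y-y'$, for independent uniform $y,y'\in Y$. Then $\hat\nu_Y=|\hat Y|^2$. If $z$ represents a point of $\cO$, then by \eqref{code} at most one $y\in Y$ has $B(z,y)=0$. Hence
\begin{equation}\label{half}
\sum_{t\in F^*}\hat Y(tz)\leq\frac{|F|}{|Y|}-1\leq-\frac12\qquad\text{if }|Y|\geq2|F|.
\end{equation}
Next let $z\in V$ be arbitrary. The average of $\psi(tB(z,y)-tB(z,z)/2)$ over $t\in\FF_q$ is always $0$ or $1$. It equals $1$ when $y$ and $y-z$ are both isotropic. Averaging over $y\in Y$ gives
\begin{equation}\label{sphere}
\nu_Y(z)\leq\frac1{q|Y|}\sum_{t\in\FF_q}|\hat Y(tz)|.
\end{equation}

For $M\geq2$, call $S,T\subseteq V$ \emph{$M$-close} if $|S|,|T|\geq N/M$ and $|S+T|\leq MN$. We use the following consequences of Result \ref{PR} without comment.
\begin{itemize}
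\item Two sets which are $M$-close to a third one are $M^3$-close.
\item If $S$ is $M$-close to some set, then $S$ is $M^{O(1)}$-close to $S$ and to $S-S$.
\item If $|S+S|,|T+T|\leq MN$ and $|S\cap T|\geq N/M$, then $S$ and $T$ are $M^3$-close.
\end{itemize}

Let $L\geq2$ be the least real number for which there are a lift $X$ and a set $G\supseteq X$ such that
\begin{equation}\label{minL}
|X|\geq\max\Big(2|F|,\frac N{Lq}\Big)\quad\text{and}\quad G\text{ is $L$-close to itself}.
\end{equation}
Taking $G=V$ shows that $L\leq N$. Fix $X$ and $G$ attaining the minimum. Let $q_0$ be the largest order of a subfield $E$ such that \eqref{near} holds for some $E$-subspace $W$, and let $q_0=1$ if there is no such subfield. Put
\[\kappa=2q_0Dr^{10},\qquad\eps=r^{-1/2}.\]

\begin{lemma}\label{count}
Let $M\geq L$, let $S$ be $M$-close to a dilate $uG$ with $u\in F^*$, and let $T\subseteq V$. Then $tS$ is $M$-close to $T$ for at most $\kappa M^{O(1/r)}$ values $t\in F^*$.
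\end{lemma}
\begin{proof}
Fix one such value $t_0$, and let $R$ consist of the quotients $t/t_0$. Then $1\in R$, and there is $M_1=M^{O(1)}$ with $|G+t'G|\leq M_1|G|$ for all $t'\in R$. If $|R|>\kappa M_1^{1/r}$, then Theorem \ref{stab} gives \eqref{near} for a subfield of order at least $|R|/2>q_0$. This is impossible.
\end{proof}

Our next aim is to show that $L<\kappa^{1/\eps}$. \emph{In Lemmas \ref{energy}, \ref{multiples} and \ref{relift} we assume, to the contrary, that $\kappa\leq L^\eps$.} Then the bound of Lemma \ref{count} is $M^{O(\eps)}$, and absolute constant factors can be absorbed in $L^\eps$.

We shall use the following dyadic summation. Let $M\geq L$, and let numbers $\theta_t\in[0,1]$ be given. If, for every $\theta\in(0,1]$, at most $(M/\theta)^{O(\eps)}$ of them are at least $\theta$, then
\begin{equation}\label{dyadic}
\sum_{\theta_t\leq\theta}\theta_t\leq\sum_{i\geq0}2^{-i}\theta\,(2^{i+1}M/\theta)^{O(\eps)}\leq\theta^{1/2}M^{O(\eps)}\qquad(0<\theta\leq1).
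\end{equation}

For $M\geq L$, a lift $Y$ is \emph{$M$-good} if $|Y|\geq N/(Mq)$ and $Y$ lies in a set which is $M$-close to a dilate of $G$. We call this set a \emph{container} of $Y$. The lift $X$ is $L$-good.

\begin{lemma}\label{energy}
Let $Y$ be $M$-good, and put $D_Y=\max(1,N/(q|Y|))$. Then
\[N\|\nu_Y\|^2\leq D_Y^2M^{O(\eps)}\leq M^3.\]
In particular, $|Y-Y|\geq N/M^3$.
\end{lemma}
\begin{proof}
Let $S$ be a container of $Y$, and put $J=\max(1,N\|\nu_Y\|^2)$. The distribution $\nu_Y$ is supported in $S-S$, and $\Spec_\alpha(Y)=\Spec_{\alpha^2}(\nu_Y)$. By Lemma \ref{spec}(ii),
\begin{equation}\label{specsum}
|\Spec_\alpha(Y)+\Spec_\alpha(Y)|\leq(MJ/\alpha)^{O(1)}N.
\end{equation}
For $t\in F^*$ put $\theta_t=\sum_z\nu_Y(z)|\hat Y(tz)|$. Suppose $\theta_t\geq\theta$, and let $T=\Spec_{\theta/2}(Y)$. Then $\nu_Y(t^{-1}T)\geq\theta/2$, so Cauchy--Schwarz gives $|t(S-S)\cap T|\geq\theta^2N/(4J)$. Hence $t(S-S)$ is $(MJ/\theta)^{O(1)}$-close to $T$. Lemma \ref{count} and \eqref{dyadic} now give $\sum_t\theta_t\leq(MJ)^{O(\eps)}$.

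Multiplying \eqref{sphere} by $N\nu_Y(z)$ and summing over $z$, we get $J\leq D_Y(MJ)^{O(\eps)}$. Thus $J\leq D_Y^2M^{O(\eps)}$, and $D_Y\leq M$.
\end{proof}

\begin{lemma}\label{multiples}
Let $Y$ be $M$-good, and let $0<\alpha\leq1$.
\begin{itemize}
\item[\rm(i)] If $Z$ is $M'$-good with $M'\geq M$, then the number of $t\in F^*$ with $tz\in\Spec_\alpha(Y)$, averaged over $z\in Z$, is at most $(M'/\alpha)^{O(\eps)}$.
\item[\rm(ii)] If $|Y|\geq2|F|$, then $\Spec_\alpha(Y)$ lies in a set which is $(M/\alpha)^{O(1)}$-close to a dilate of $G$.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma \ref{energy}, and Lemma \ref{spec}(i) applied to $\nu_Y$, there is a constant $C_2$ such that $Y^*=\Spec_{M^{-C_2}}(Y)$ has at least $N/M^{O(1)}$ elements. The set $\Sigma_\alpha=\Spec_{\alpha M^{-C_2}}(Y)$ contains both $Y^*$ and $\Spec_\alpha(Y)$. By \eqref{specsum}, it is $(M/\alpha)^{O(1)}$-close to $Y^*$.

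(i) Let $S$ be a container of $Z$, and put $Z_t=\{z\in Z:tz\in\Spec_\alpha(Y)\}$. If $|Z_t|\geq\theta|Z|$, then $Z_t$ is $(M'/\theta)$-good, so $|Z_t-Z_t|\geq N(\theta/M')^3$. Moreover, $t(Z_t-Z_t)$ lies in both $t(S-S)$ and $\Sigma_\alpha-\Sigma_\alpha$. Therefore
\begin{equation}\label{tS}
|Z_t|\geq\theta|Z|\quad\Longrightarrow\quad tS\text{ is $(M'/(\alpha\theta))^{O(1)}$-close to }Y^*.
\end{equation}
The required average is $\sum_t|Z_t|/|Z|$. So (i) follows from Lemma \ref{count} and \eqref{dyadic}.

(ii) Take $Z=Y$, and let $\theta_t$ be the average of $|\hat Y(ty)|$ over $y\in Y$. If $\theta_t\geq\theta$, then $ty\in\Spec_{\theta/2}(Y)$ for at least $\theta|Y|/2$ elements $y$. By \eqref{tS}, $tS$ is then $(M/\theta)^{O(1)}$-close to $Y^*$. By Lemma \ref{count} and \eqref{dyadic}, the $\theta_t\leq1/M$ have sum less than $1/2$. But $\sum_t\theta_t\geq1/2$ by \eqref{half}. So some $\theta_t$ exceeds $1/M$, and $Y^*$ is $M^{O(1)}$-close to a dilate of $G$. Hence $\Sigma_\alpha$ is the required set.
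\end{proof}

\begin{lemma}\label{relift}
Let $Y$ be $M$-good, with $|Y|\geq2|F|$. Then there is an $M^{O(1)}$-good lift $Z$ with $|Z|\geq|\cO|/2$ and $Z\subseteq\Spec_{\alpha_0}(Y)$, where $\alpha_0=M^{-O(\eps)}$.
\end{lemma}
\begin{proof}
Put $\alpha_i=2^{-i}M^{-C_3\eps}$ for $i\geq0$, with $C_3$ large. For $i\geq1$, let $n_i(P)$ be the number of vectors in $\Spec_{\alpha_i}(Y)$ representing $P\in\cO$, and let $\cO_i=\{P:n_i(P)>0\}$. Discard the points of every $\cO_i$ with $|\cO_i|<\alpha_i|\cO|$. This removes at most $\alpha_0|\cO|\leq|\cO|/4$ points.

For every other $i$, choose representatives of $\cO_i$ in $\Spec_{\alpha_i}(Y)$. By Lemma \ref{multiples}(ii) and $D\leq L$, they form an $(M/\alpha_i)^{O(1)}$-good lift. So $\sum_Pn_i(P)\leq(M/\alpha_i)^{O(\eps)}|\cO|$ by Lemma \ref{multiples}(i), where the implied constant does not depend on $C_3$.

Let $\sigma(P)$ be the sum of $|\hat Y(z)|$ over the representatives $z$ of $P$ outside $\Spec_{\alpha_0}(Y)$. The sum of $\sigma(P)$ over the points not discarded is at most
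\[|\cO|\sum_{i\geq1}2\alpha_i(M/\alpha_i)^{O(\eps)}\leq|\cO|/8,\]
provided that $C_3$ is large enough. Hence at least $|\cO|/2$ points have $\sigma(P)<1/2$. By \eqref{half}, each of them has a representative in $\Spec_{\alpha_0}(Y)$. Choosing one for each point gives $Z$, which is $M^{O(1)}$-good by Lemma \ref{multiples}(ii).
\end{proof}

The next proof passes from a large spectrum to additive structure, as in \cite{BZ,Shk}. The truncation of the measure is the usual one; compare \cite{BG}.

\begin{proposition}\label{smallL}
We have $L<\kappa^{1/\eps}$.
\end{proposition}
\begin{proof}
Suppose not. Apply Lemma \ref{relift} to $X$ to get a lift $Y$, and then to $Y$ to get a lift $Z$. Both are $L^{O(1)}$-good and have at least $|\cO|/2$ elements, and $Z\subseteq\Spec_\alpha(Y)$ with $\alpha=L^{-O(\eps)}$. Since $D_Y,D_Z\leq2D\leq L^\eps$, Lemma \ref{energy} shows that $\|\nu_Y\|^2$ and $\|\nu_Z\|^2$ are at most $L^{O(\eps)}/N$.

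We have
\[\sum_u\nu_Y(u)\hat Z(u)=\frac1{|Z|}\sum_{z\in Z}|\hat Y(z)|^2\geq\alpha^2.\]
So $\Spec_{\alpha^2/2}(Z)$ has $\nu_Y$-measure at least $\alpha^2/2$. By Cauchy--Schwarz, it has at least $L^{-O(\eps)}N$ elements. Write $\nu=\nu_Z$. As $\|\nu*\nu\|^2=N^{-2}\sum_u|\hat Z(u)|^8$, there is an $M$ with $8\leq M=L^{O(\eps)}$ such that
\[\|\nu\|^2\leq M/N,\qquad\|\nu*\nu\|^2\geq1/(MN).\]

Split $\nu=\nu_0+\nu_1+\nu_2$, where $\nu_0$ keeps the values below $1/(M^3N)$ and $\nu_2$ those above $M^3/N$. Then $\|\nu_0\|^2\leq1/(M^3N)$, and $\nu_2$ has total mass at most $M^{-2}$. By Young's inequality,
\[\|\nu*\nu-\nu_1*\nu_1\|=\|(\nu_0+\nu_2)*(\nu+\nu_1)\|\leq4M^{-3/2}N^{-1/2}\leq\tfrac12\|\nu*\nu\|.\]
So the support of $\nu_1$ has at most $M^3N$ elements and contains at least $N^3/(4M^{13})$ additive quadruples. By Result \ref{BSG}, it has a subset $G'$ which is $M^{O(1)}$-close to itself. Then $\nu(G')\geq M^{-O(1)}$. Hence, for some $z_0\in Z$, the lift $X'=Z\cap(z_0+G')$ has at least $M^{-O(1)}|Z|$ elements.

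The pair $X'$, $z_0+G'$ satisfies \eqref{minL} with $L^{1/2}$ in place of $L$. Here $|X'|\geq N^{1/2}/q\geq2|F|$, because $L\leq N$. This contradicts the minimality of $L$.
\end{proof}

\begin{corollary}\label{subspace}
We have $q_0\geq p$, $\kappa\leq q_0^{\sqrt r}$ and $L\leq q_0^{r}$.
\end{corollary}
\begin{proof}
Suppose $q_0=1$. Then $\log L=O(r^{5/6})$ by Proposition \ref{smallL}. Put $\gamma(t)=\log(|G+tG|/|G|)$, so that $\gamma(1)\leq2\log L$. By Result \ref{PR}, $\gamma(tt')\leq\gamma(t)+\gamma(t')$ and $\gamma(t+1)\leq\gamma(t)+3\gamma(1)$ for $t,t'\neq0$. Using binary expansions, as in \cite{Bu}, we get
\[\gamma(t)=O(r^{5/6}\log p)\leq r\log(p-1)\qquad(t\in\FF_p^*).\]
Theorem \ref{stab}, with $R=\FF_p^*$, now contradicts $q_0=1$. Thus $q_0\geq p>r^{10}$, so $\kappa\leq q_0^{3+r^{1/3}}\leq q_0^{\sqrt r}$. The bound on $L$ follows from Proposition \ref{smallL}.
\end{proof}

Let $E$ be the subfield of order $q_0$, and let $W$ be an $E$-subspace satisfying \eqref{near}. Then $q_0^{-2\Phi}N\leq|W|\leq|G+W|\leq q_0^{2\Phi}N$, and $G$ meets at most $q_0^\Phi$ cosets of $W$. So some coset satisfies
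\begin{equation}\label{start}
|X\cap(v_0+W)|\geq q_0^{-4\Phi}|W|/q.
\end{equation}

Let $U$ be an $E$-subspace of $W$, and put $\Delta_U=\dim_E(W/U)$. The set
\[U^\circ=\{\xi\in V:\psi(B(\xi,u))=1\text{ for all }u\in U\}\]
is an $E$-subspace of order $N^2/|U|$. For $t\in F$ put $U_t=\{u\in U:tu\in U^\circ\}$ and $\rho(t)=\dim_E(U/U_t)$. Finally, put
\[T_U=\{t\in F:\rho(t)=0\},\qquad\Theta_U=\sum_{t\in F}q_0^{-\rho(t)/4}.\]
The set $T_U$ is an $E$-subspace of $F$, and $|T_U|\leq\Theta_U$.

\begin{lemma}\label{theta}
There is a constant $C_4\geq1$ such that $\Theta_U\leq q_0^{C_4(\sqrt r+\Delta_U/r)}$. Every coset of $U$ contains at most $\Theta_U|U|/q$ isotropic vectors.
\end{lemma}
\begin{proof}
Let $j\geq0$ and $M=q_0^{2\Phi+\Delta_U+j}$. The space $U$ is $M$-close to $G$. If $t\neq0$ and $\rho(t)=j$, then $|tU+U^\circ|=q_0^j|U^\circ|$, so $tU$ is $M$-close to $U^\circ$. By Lemma \ref{count} and Corollary \ref{subspace}, there are at most $q_0^{O(\sqrt r+(\Delta_U+j)/r)}$ such $t$. Summing over $j$ proves the first claim.

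The proportion of isotropic vectors in a coset is $q^{-1}\sum_{t\in\FF_q}\tau_t$, where $\tau_t$ is the average of $\psi(tB(x,x))$ over the coset. Expanding $|\tau_t|^2$ and substituting $x'=x+u$, only the terms with $u\in U_t$ survive. Thus $|\tau_t|\leq q_0^{-\rho(t)/2}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{mainth} (case $p>r^{10}$): }
Put $\beta=42C_4\sqrt r$. Among all cosets $v+U$ of $E$-subspaces $U$ of $W$, choose one maximizing
\[\Psi=\frac{q\,|X\cap(v+U)|}{|U|}\;q_0^{-\Delta_U/4}\,|T_U|^\beta,\]
and put $Y=X\cap(v+U)$. By \eqref{start} and Lemma \ref{theta},
\[q_0^{-4\Phi}\leq\Psi\leq\Theta_U^{1+\beta}q_0^{-\Delta_U/4}.\]
Hence $\Delta_U/4\leq4\Phi+O(r)+O(\Delta_U/\sqrt r)$, and so $\Delta_U\leq40\Phi$. It follows that $\Theta_U\leq q_0^{41C_4\sqrt r}\leq q_0^\beta/2$ and $|T_U|^\beta\leq q_0^{O(r)}\leq q_0^\Phi$. The lower bound on $\Psi$ and \eqref{assume} now give
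\begin{equation}\label{big}
|Y|\geq q_0^{-47\Phi}N/q>2|F|.
\end{equation}

For $t\in F$, let $\omega_t$ be the average of $\psi(tB(x,y))$ over $x,y\in Y$. Writing $x=v+u$ and $y=v+u'$, we have
\[\psi(tB(x,y))=f_1(u)f_2(u')\,\psi(tB(u,u')),\]
where the functions $f_1,f_2$ depend on $t$ and have modulus one.

Suppose $t\in T_U$. Then the last factor is $1$. Taking $x=y\in Y$ shows that $f_2=\overline{f_1}$ on $Y-v$. So $\omega_t\geq0$, and clearly $\omega_0=1$.

Suppose $t\notin T_U$, and put $\rho=\rho(t)$. Then $T_{U_t}\supseteq T_U+Et$, so $|T_{U_t}|\geq q_0|T_U|$. By the maximality of $\Psi$, every coset of $U_t$ contains at most $q_0^{-3\rho/4-\beta}|Y|$ elements of $Y$. Let $\bar t=t^q$. The function $\psi(tB(u,u'))$ is a perfect pairing between $U/U_t$ and $U/U_{\bar t}$. Hence $\rho(\bar t)=\rho$, the same bound holds for the cosets of $U_{\bar t}$, and the matrix of the pairing has operator norm $q_0^{\rho/2}$. Grouping $u$ and $u'$ by cosets, we obtain
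\[|\omega_t|\leq q_0^{\rho/2}\,q_0^{-3\rho/4-\beta}=q_0^{-\rho/4-\beta}.\]

Altogether, $\sum_{t\in F}\omega_t\geq1-q_0^{-\beta}\Theta_U\geq1/2$. But for $x,y\in Y$ we have $B(x,y)=0$ only if $x=y$. So this sum equals $|F|/|Y|$, which contradicts \eqref{big}. \qed

\section{Partial ovoids}\label{partial}
In this section we record what the argument gives for partial ovoids, and show that the exponent of $q$ is best possible for quadrics.

\begin{theorem}\label{partialth}
There is an absolute constant $d_0$ such that the following holds for all $d\geq d_0$ and all prime powers $q$.
\begin{itemize}
\item A partial ovoid of a non-singular quadric of $\PG(d-1,q)$ has fewer than $\exp(-d^{1/34})\,q^{d/2-1}$ points.
\item A partial ovoid of $\cH(d-1,q^2)$ has fewer than $\exp(-d^{1/34})\,q^{d-1}$ points.
\end{itemize}
\end{theorem}
\begin{proof}
Section \ref{proof} shows that \eqref{assume} is impossible for every sufficiently large $r$. Take $r=\lfloor d^{1/11}\rfloor$. Then $D\geq\exp(d^{1/34})$ for large $d$, and $N/q$ equals $q^{d/2-1}$ or $q^{d-1}$, respectively.
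\end{proof}

\begin{remark}
The following example is a simple relative of the lattice construction in \cite{CKW}. Fix $d\geq5$, let $p$ be a large prime, and take all vectors $x$ of positive integers with $x_1^2+\cdots+x_d^2=p$. Two distinct such vectors satisfy $0<x\cdot y<p$. So they give distinct non-collinear points of the quadric $x_1^2+\cdots+x_d^2=0$ of $\PG(d-1,p)$. By the classical asymptotic formula for sums of squares, there are at least $c_d\,p^{d/2-1}$ of them, with $c_d>0$. Hence the exponent $d/2-1$ in Theorem \ref{partialth} cannot be lowered.
\end{remark}

\end{document}
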